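\documentclass[11pt,oneside,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=28mm]{geometry}
\usepackage[linktocpage,colorlinks=true]{hyperref}

\newcommand{\KK}{\mathbb{K}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\CG}{\mathfrak{C}}
\newcommand{\AG}{\mathfrak{A}}
\newcommand{\SG}{\mathfrak{S}}
\newcommand{\OOO}{\mathscr{O}}
\newcommand{\MM}{\mathscr{M}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\Cr}{\operatorname{Cr}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\mult}{\operatorname{mult}}

\newtheorem{theoremintr}{Theorem}
\newtheorem{corollaryintr}[theoremintr]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
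\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\begin{document}

\title{Finite groups detect irrationality in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that for every $n\geqslant 3$ there is a finite abelian group which acts
faithfully on a rationally connected $n$-fold but does not embed into the Cremona group
of rank~$n$. The number of such groups grows at least exponentially with~$n$. For every
$n\geqslant 5$ we also find infinitely many finite groups which act faithfully on a
rationally connected $n$-fold but on no stably rational one.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

Throughout, the ground field $\KK$ is algebraically closed and has characteristic zero.

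A finite group embeds into the Cremona group $\Cr_n=\operatorname{Bir}(\PP^n)$ exactly
when it acts faithfully on a rational variety of dimension~$n$. The usual way to study
such an action is to run the equivariant minimal model program, and then to look for
invariant (pluri-)anti-canonical divisors on the resulting Fano varieties. How singular
these divisors can be is measured by the $G$-coregularity of Loginov, Przyjalkowski and
Trepalin~\cite{LPT25}.

This approach does not see rationality. Accordingly, the general restrictions on finite
subgroups of $\Cr_n$, such as the Jordan property~\cite{PS16,Bi21} and the bound
$pn/(p-1)$ on the rank of abelian $p$-subgroups~\cite{KZ24}, hold for all rationally
connected varieties. So one may ask whether rationality imposes any further restriction
on the groups.

For $n\leqslant 2$ it does not, because the two classes of varieties coincide. For $n=3$
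it does. Prokhorov~\cite{Pr12} showed that $\mathrm{PSL}_2(\FF_{11})$ acts on a rationally
connected threefold but does not embed into~$\Cr_3$, and Loginov~\cite{Lo26a,Lo26b}
recently proved that exactly four abelian groups have this property. Their proofs use the
theory of Fano threefolds and the classification of three-dimensional terminal
singularities. We do not know of earlier examples with $n\geqslant4$. Taking the product
with a cyclic group acting on $\PP^1$ need not give one: the group $\CG_4^4$ does not embed
into $\Cr_3$, while $\CG_4^5$ embeds into $\Cr_4$, see~\cite{Lo26b}. Here and below
$\CG_m$, $\AG_m$, and $\SG_m$ stand for the cyclic, alternating, and symmetric groups.

In this paper we answer the question in all dimensions, and we do so with abelian groups.

\begin{theoremintr}[see Theorem~\ref{thm-abelian}]
\label{int-abelian}
Let $n\geqslant 3$, and let $q$ be the power of $2$ with $n\leqslant q<2n$. The group
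\[
A_n=\CG_2\times\CG_q^{\,q-n}\times\CG_{2q}^{\,2n-q}
\]
acts faithfully on a rationally connected $n$-fold, but does not embed into $\Cr_n$. The
number of abelian $2$-groups with these two properties grows at least exponentially
with~$n$.
\end{theoremintr}

The group $A_3$ is one of Loginov's four groups. Our second result shows that the
difference between the two classes of groups is not confined to finitely many cases in
each dimension, and that it persists for stably rational varieties. Let
$\Gamma=\CG_5^5\rtimes\AG_6$ be the group of automorphisms of the Fermat quintic
$F_5\subset\PP^5$ generated by diagonal transformations and even permutations of the
coordinates.

\begin{theoremintr}[see Theorem~\ref{thm-series}]
\label{int-series}
Let $n\geqslant 4$, and let $\ell$ be a prime which is large enough in terms of~$n$. Every
rationally connected $n$-fold with a faithful action of $\Gamma\times\CG_\ell^{\,n-4}$ is
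birational to $F_5\times\PP^{n-4}$, and is not stably rational. In particular, for each
$n\geqslant5$ infinitely many finite groups act faithfully on a rationally connected
$n$-fold but do not embed into $\Cr_n$.
\end{theoremintr}

To prove statements of this kind one has to control \emph{all} rationally connected
varieties with an action of a given group, including Fano varieties with arbitrary
terminal singularities. We say that an abelian $p$-group
$A=\CG_{q_1}\times\dots\times\CG_{q_{n+1}}$ of exponent $Q$ is of \emph{Fermat type} if
$\sum 1/q_i=1$. Such a group acts on the $n$-dimensional weighted Fano hypersurface
\[
F_A=\{x_0^Q+x_1^{q_1}+\dots+x_{n+1}^{q_{n+1}}=0\}.
\]
Our main tool is the following statement, which for $n=3$ is due to
Loginov~\cite{Lo26a,Lo26b}.

\begin{theoremintr}[see Theorem~\ref{thm-unique}]
\label{int-unique}
Let $A$ be a $2$-group of Fermat type, or let $A=\CG_p^p$ for a prime~$p$. Every rationally
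connected variety of dimension $\dim F_A$ with a faithful action of $A$ is birational
to~$F_A$.
\end{theoremintr}

One consequence is that the bound of Koll\'ar and Zhuang, which is optimal for rationally
connected varieties, is not optimal for Cremona groups for any prime $p\geqslant5$.

\begin{corollaryintr}[see Corollary~\ref{cor-rank}]
For a prime $p\geqslant5$, the maximal rank of an abelian $p$-subgroup of $\Cr_{p-1}$ equals
$p-1$.
\end{corollaryintr}

The proof of Theorem~\ref{int-unique} uses no classification of singularities. It rests on
a congruence modulo $p$ for equivariant Euler characteristics, which forces a Fano variety
with an action of $A$ to carry at least $p+1$ invariant anti-canonical divisors. Using
$p$-divisibility of Euler characteristics to restrict group actions goes back to
Haution~\cite{Ha19} and to Koll\'ar and Zhuang~\cite{KZ24}, and our computation in the group
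algebra is in the spirit of Olson~\cite{Ol69}. The invariant $c(A)$ used below is taken
from~\cite{Lo26b}, where a threefold is also recovered from an invariant anti-canonical
divisor. Irrationality is proved by the methods of Pukhlikov and Corti in
Theorem~\ref{int-abelian}, and by the degeneration method of Koll\'ar, Totaro,
Colliot-Th\'el\`ene and Pirutka in Theorem~\ref{int-series}.

We do not classify the finite abelian subgroups of $\Cr_n$. Also, all the groups in
Theorems~\ref{int-abelian} and~\ref{int-series} embed into $\Cr_{n+1}$, and we do not know
whether a larger gap can occur.

\medskip

Here is the plan of the paper. Section~\ref{sec-prelim} contains the notation and basic
facts on groups of Fermat type. In Section~\ref{sec-euler} we prove the congruence, and in
Section~\ref{sec-unique} we deduce Theorem~\ref{int-unique}. Theorems~\ref{int-abelian}
and~\ref{int-series} are proved in Sections~\ref{sec-abelian} and~\ref{sec-series}.
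Section~\ref{sec-questions} contains examples and open questions.

\section{Preliminaries}
\label{sec-prelim}

Our terminology for the minimal model program (MMP) follows~\cite{KM98}. We write
$a(E,X,B)$ for the \emph{log} discrepancy of a divisor $E$ with respect to $(X,B)$.

\subsection{Group actions}
A birational action of a finite group $G$ can be made regular on a smooth projective
model. If this model is rationally connected, the $G$-equivariant MMP ends with a
$G\QQ$-Mori fiber space, see~\cite{Pr21}. When the base is a point, we get a
\emph{$G\QQ$-Fano variety}. It is terminal, and every non-zero effective invariant divisor
on it is $\QQ$-Cartier and ample.

The \emph{inertia group} $I_Z$ of an irreducible subvariety $Z$ consists of the elements
that fix $Z$ pointwise. For a faithful action on a normal variety $X$, inertia groups of
prime divisors are cyclic. The \emph{branch divisor} of the quotient map $\pi\colon X\to Y$
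is the $\QQ$-divisor $\Delta=\sum(1-1/m_i)D_i$, where $m_i$ is the ramification index over
$D_i$. It satisfies $K_X=\pi^*(K_Y+\Delta)$.

We say that $X$ is of \emph{$G$-Fano type} if there is an invariant boundary $B$ such that
$(X,B)$ is klt and $-(K_X+B)$ is ample.

\subsection{Pairs and singularities}
Besides the Kawamata--Viehweg and Nadel vanishing theorems and inversion of adjunction, we
use the following facts.

\begin{itemize}
\item[(F1)] If $(X,B)$ is klt and $-(K_X+B)$ is ample, then $X$ is rationally
connected~\cite{Zh06}.
\item[(F2)] If $(X,B)$ is lc but not klt, and $-(K_X+B)$ is ample, then $(X,B)$ has a unique
minimal lc center~\cite[Theorem~6.6]{Am03}. This center is rationally connected by
subadjunction~\cite{FG12} and~(F1).
\item[(F3)] Let a finite group act on a klt germ $x\in X$ of dimension at least $2$. Then
there is an equivariant plt blow-up of $x$. It is obtained by pulling back a plt blow-up of
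the quotient pair, see \cite[Lemma~1]{Xu14} and \cite[Lemma~2.13]{LX20}. Its exceptional
divisor is rationally connected by~(F1).
\item[(F4)] If $Y$ is $\QQ$-factorial, $(Y,\sum b_iB_i)$ is lc, and all the $B_i$ contain an
irreducible subvariety $Z$, then $\sum b_i\leqslant\operatorname{codim}Z$,
see~\cite[Theorem~18.22]{Ko92}. For a klt pair the inequality is strict.
\item[(F5)] If $D$ is a $\QQ$-Cartier Weil divisor on a klt variety $Y$, then $\OOO_Y(D)$ is
Cohen--Macaulay~\cite[Corollary~5.25]{KM98}.
\end{itemize}

\subsection{Complexity of abelian groups}
As in~\cite{Lo26b}, the \emph{complexity} of an abelian $p$-group $A=\prod\CG_{q_i}$ is
\[
c(A)=\sum\left(1-\frac1{q_i}\right).
\]
The inequalities in the next lemma are proved in~\cite{Lo26b}. We also need the case of
equality.

\begin{lemma}
\label{lem-subadditive}
Let $B$ be a subgroup of an abelian $p$-group $A$. Then $c(A)\leqslant c(B)+c(A/B)$, and
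equality implies $A\cong B\times A/B$. If $B$ is non-trivial, then $c(A/B)<c(A)$.
\end{lemma}

\begin{proof}
Denote by $A[m]$ the $m$-torsion subgroup of $A$. The formula
\[
c(A)=\left(1-\frac1p\right)^2\sum_{k\geqslant1}p^{1-k}\log_p|A[p^k]|
\]
holds for cyclic groups, and so for all $A$. We have
$|(A/B)[p^k]|\leqslant|A[p^k]|\leqslant|B[p^k]|\cdot|(A/B)[p^k]|$. It remains to note that
the numbers $|A[p^k]|$ determine $A$ up to isomorphism.
\end{proof}

\begin{definition}
An abelian $p$-group $A=\CG_{q_1}\times\dots\times\CG_{q_{n+1}}$ with
$1<q_1\leqslant\dots\leqslant q_{n+1}=Q$ is of \emph{Fermat type} if $\sum1/q_i=1$, that is,
if $c(A)=n$.
\end{definition}

\begin{remark}
\label{rem-indecomposable}
If a group of Fermat type is isomorphic to $B\times B'$ with both factors non-trivial, then
$c(B)$ is not an integer. Indeed, the corresponding partial sum of the $1/q_i$ lies strictly
between $0$ and~$1$. Note also that $Q=2$ only for $n=1$.
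\end{remark}

\subsection{Weighted Fermat hypersurfaces}
\label{subsec-fermat}
Let $A$ be of Fermat type with $c(A)=n$. Put $q_0=Q$ and $w_i=Q/q_i$, so that
$w_0+\dots+w_{n+1}=Q+1$. Define
\[
F_A=\{x_0^{q_0}+\dots+x_{n+1}^{q_{n+1}}=0\}\subset\PP(w_0,\dots,w_{n+1}).
\]
The number of weights equal to $1$ is at least $2$ and is congruent to $1$ modulo $p$, so it
is at least $p+1$. The group $A$ acts faithfully on $F_A$ by scaling $x_1,\dots,x_{n+1}$.
The quotient is $\PP^n=\{\sum y_i=0\}$, where $y_i=x_i^{q_i}$. The branch divisor is
\[
\Delta_A=\sum_{i=0}^{n+1}\left(1-\frac1{q_i}\right)H_i,\qquad H_i=\{y_i=0\},
\]
and $\deg(K_{\PP^n}+\Delta_A)=-1/Q$. Hence $F_A$ is a klt Fano variety, and it is rationally
connected by~(F1).

\begin{lemma}
\label{lem-recognize}
Let $n\geqslant2$, and let $A$ act faithfully on a klt variety $X$ with $X/A=\PP^n$. Assume
that the branch divisor is $\Delta=\sum_{i=0}^{n+1}(1-1/m_i)H_i$, where the $H_i$ are distinct
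hyperplanes, $m_0=Q$, and $\deg(K_{\PP^n}+\Delta)=-1/Q$. Then $X\cong F_A$, equivariantly up
to an automorphism of~$A$.
\end{lemma}

\begin{proof}
We have $\sum_{i\geqslant1}1/m_i=1$. Suppose that a point lies on all the hyperplanes except
possibly $H_j$. Then its blow-up has log discrepancy at most $1/Q-1/m_j\leqslant0$, which is
impossible. So the hyperplanes are in general position, and we may write $H_i=\{y_i=0\}$
with $\sum y_i=0$. By Kummer theory, $\KK(X)$ is contained in the field generated over
$\KK(\PP^n)$ by the roots $(y_i/y_0)^{1/m_i}$. Thus $A$ is a quotient of
$\prod_{i\geqslant1}\CG_{m_i}$. Both groups have complexity~$n$, so they coincide by
Lemma~\ref{lem-subadditive}.
\end{proof}

\begin{lemma}
\label{lem-canonical}
Let $D\sim_{\QQ}-K_{F_A}$ be an effective $A$-invariant $\QQ$-divisor. Then
$a(E,F_A,D)\geqslant1$ for every exceptional divisor $E$ over $F_A$.
\end{lemma}

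\begin{proof}
The divisor $D$ is the pullback of $\frac1QD'$, where $D'$ is an effective $\QQ$-divisor of
degree~$1$ on $\PP^n$. Write the restriction of $\ord_E$ to $\KK(\PP^n)$ as $e\cdot v$, where
$v$ is the valuation of an exceptional divisor over $\PP^n$. Put $v_i=v(H_i)$, and let
$\alpha\in\ZZ_{\geqslant0}$ be the log discrepancy of $v$ with respect to $(\PP^n,\sum H_i)$.
Then
\[
a(E,F_A,D)=e\left(\alpha+\sum_{i=0}^{n+1}\frac{v_i}{q_i}-\frac{v(D')}{Q}\right).
\]

Assume that $\alpha\geqslant1$. The multiplicities of $D'$ are at most $1$, so $(\PP^n,D')$
is canonical. This means that $v(D')\leqslant\alpha+\sum v_i-1$. Therefore
$a(E,F_A,D)\geqslant\alpha-(\alpha-1)/Q\geqslant1$.

Assume that $\alpha=0$. Then $v$ is monomial with respect to the hyperplanes $H_i$
containing its center. So at least two of the $v_i$ are positive, and $v(D')\leqslant v_j$,
where $v_j=\max v_i$. Put $u_i=ev_i$. The numbers
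$t_i=(u_i-u_0)/q_i=\ord_E(x_i/x_0^{w_i})$ are integers, and hence so is
\[
N=\sum_{i\geqslant1}\frac{u_i}{q_i}=u_0+\sum_{i\geqslant1}t_i.
\]
We obtain $a(E,F_A,D)\geqslant N-(u_j-u_0)/Q\geqslant N-t_j$. The integer $N-t_j$ equals $N$
if $j=0$, and equals $u_0/q_j+\sum_{i\neq0,j}u_i/q_i$ otherwise. It is positive, since
$u_i>0$ for some $i\neq j$.
\end{proof}

\section{Euler characteristics modulo $p$}
\label{sec-euler}

Let $A$ be an abelian $p$-group of exponent $Q$, and let $\Lambda$ be its character group.
For an $A$-equivariant coherent sheaf $\mathscr F$ on a projective variety, we denote by
\[
\chi_A(\mathscr F)=\sum(-1)^i\,[H^i(\mathscr F)]\in\FF_p[\Lambda]
\]
its equivariant Euler characteristic reduced modulo $p$. For $s\in\QQ$, let
$\mathfrak a_s\subset\FF_p[\Lambda]$ be the ideal generated by the products
\[
(\psi_1-1)\cdots(\psi_k-1),\qquad \psi_i\in\Lambda,\qquad
\sum_{i=1}^k\frac1{\ord\psi_i}\geqslant s.
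\]
The empty product is allowed. For $s>0$ the ideal $\mathfrak a_s$ is contained in the
augmentation ideal~$\mm$. If $A'$ is a quotient of $A$, then the ideal $\mathfrak a_s$
for $A'$ is contained in the ideal $\mathfrak a_s$ for~$A$.

\subsection{The basic congruence}

\begin{proposition}
\label{prop-congruence}
Let $A$ act faithfully on a smooth irreducible projective variety $V$ of dimension $d$. Then
$\chi_A(\OOO_V)\in\mathfrak a_{c(A)-d}$.
\end{proposition}

\begin{proof}
Write $\Lambda$ as a product of cyclic groups generated by characters $\psi_j$ of orders
$q_j$. Choose semi-invariant rational functions $f_j$ with characters $\psi_j$. Let $Y$ be a
smooth projective model of $V/A$ on which the divisors of all the functions $f_j^{q_j}$ are
supported on a simple normal crossing divisor $\sum E_k$. Write
$\operatorname{div}(f_j^{q_j})=\sum_k c_{kj}E_k$. The normalization of $Y$ in $\KK(V)$ has
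quotient singularities, so it may be used to compute $\chi_A(\OOO_V)$. Decomposing its
structure sheaf into eigensheaves, we get
\begin{equation}
\label{eq-eigensheaves}
\chi_A(\OOO_V)=\sum_{0\leqslant a_j<q_j}\varphi(a)\prod_j\psi_j^{a_j},
\end{equation}
where
\[
\varphi(a)=\chi\Bigl(Y,\OOO_Y\bigl(\textstyle\sum_k\lfloor N_k/Q\rfloor E_k\bigr)\Bigr),
\qquad N_k=\sum_jc_{kj}\,\frac Q{q_j}\,a_j.
\]

The function $\chi(Y,\OOO_Y(\sum m_kE_k))$ is an integer-valued polynomial of degree at most
$d$ in the $m_k$. So it is an integral linear combination of the products
$\prod\binom{m_k}{e_k}$ with $\sum e_k\leqslant d$. In $\FF_p[[T]]$ we have
$(1+T)^Q=1+T^Q$, and hence $\binom{\lfloor N/Q\rfloor}{e}\equiv\binom N{eQ}\pmod p$ for every
$N\in\ZZ$. Therefore $\prod\binom{\lfloor N_k/Q\rfloor}{e_k}$ is congruent to the coefficient
of $\prod T_k^{e_kQ}$ in the power series
\[
\prod_k(1+T_k)^{N_k}=\prod_j(1+z_j)^{a_j},\qquad
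z_j=\prod_k\bigl(1+T_k^{Q/q_j}\bigr)^{c_{kj}}-1,
\]
taken over $\FF_p$. The series $z_j$ does not depend on $a$ and has order at least $Q/q_j$.
It follows that, modulo $p$, the function $\varphi$ is a linear combination of the functions
$\prod_j\binom{a_j}{b_j}$ with $\sum b_j/q_j\leqslant d$. We may drop the terms in which some
$b_j\geqslant q_j$, as they vanish in the range of summation in~\eqref{eq-eigensheaves}.

For a power $q$ of $p$ we have $\sum_{a<q}T^a=(T-1)^{q-1}$ in $\FF_p[T]$. Taking the $b$-th
Hasse derivative gives
\[
\sum_{a=0}^{q-1}\binom ab T^a=\binom{q-1}{b}T^b(T-1)^{q-1-b}.
\]
Thus \eqref{eq-eigensheaves} is a sum of multiples of the products
$\prod(\psi_j-1)^{q_j-1-b_j}$, and for each of them
$\sum(q_j-1-b_j)/q_j\geqslant c(A)-d$.
\end{proof}

For elementary abelian groups the next statement is \cite[Corollary~11]{KZ24}, and in
dimension at most $3$ it is proved in~\cite{Lo26b}.

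\begin{corollary}
\label{cor-bound}
If an abelian $p$-group $A$ acts faithfully on a rationally connected variety $V$, then
$c(A)\leqslant\dim V$.
\end{corollary}

\begin{proof}
On a smooth projective model we have $\chi_A(\OOO_V)=1\notin\mm$.
\end{proof}

\subsection{Torsion sheaves}
\label{subsec-torsion}
In this subsection $A$ is of Fermat type with $c(A)=n\geqslant2$, and $X$ is a projective klt
variety of dimension $n$ with a faithful action of~$A$.

\begin{lemma}
\label{lem-deep}
Let $Z\subset X$ be an irreducible invariant subvariety of codimension $j\geqslant2$. Then
\[
c(A/I_Z)-\dim Z>\frac1Q.
\]
\end{lemma}

\begin{proof}
Cut $X$ by the pullbacks of $n-j$ general very ample divisors on $X/A$. At a point of $Z$ we
obtain a klt germ of dimension $j$ with a faithful action of $I=I_Z$. Let $C\subset I$ be the
inertia group of the exceptional divisor given by~(F3). Then $C$ is cyclic, and
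$c(I/C)\leqslant j-1$ by Corollary~\ref{cor-bound}. If the assertion fails, then
\[
n=c(A)\leqslant c(C)+c(I/C)+c(A/I)\leqslant
\left(1-\frac1Q\right)+(j-1)+\left(n-j+\frac1Q\right)=n.
\]
So $c(I/C)=j-1$, and $A\cong C\times I/C\times A/I$ by Lemma~\ref{lem-subadditive}. Since
$0<j-1<n$, this contradicts Remark~\ref{rem-indecomposable}.
\end{proof}

Let $J\subset\FF_p[\Lambda]$ be the ideal generated by $\mm^2$ and by the elements $\psi-1$
with $\ord\psi<Q$. It contains $\mathfrak a_s$ for every $s>1/Q$. The characters of order
less than $Q$ form a subgroup containing $\Lambda^p$, and $\mm/\mm^2\cong\Lambda/\Lambda^p$.
Hence
\begin{equation}
\label{eq-J}
\psi-1\in J\quad\text{if and only if}\quad\ord\psi<Q.
\end{equation}
For an invariant prime divisor $P\subset X$, put
$\varepsilon(P)=\chi_A(\OOO_{\widetilde P})$, where $\widetilde P$ is an equivariant
resolution of~$P$.

\begin{proposition}
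\label{prop-torsion}
One has $\varepsilon(P)\in\mm$, and $\varepsilon(P)\in J$ unless $|I_P|=Q$. For every
equivariant coherent torsion sheaf $\mathscr F$ on $X$ one has
\[
\chi_A(\mathscr F)\equiv\sum_P\operatorname{length}_P(\mathscr F)\,\varepsilon(P)\pmod J,
\]
where the sum is over invariant prime divisors, and the length is taken at the generic
point of~$P$. In particular, $\chi_A(\mathscr L)\equiv\chi_A(\OOO_X)\pmod\mm$ for every
equivariant coherent sheaf $\mathscr L$ of rank one.
\end{proposition}

\begin{proof}
The group $I_P$ is cyclic, so $c(A/I_P)-\dim P\geqslant1-c(I_P)=1/|I_P|$ by
Lemma~\ref{lem-subadditive}. The first assertion now follows from
Proposition~\ref{prop-congruence}.

Let $Z\neq X$ be the orbit of an irreducible subvariety $Z_1$. The generic stalk at $Z_1$ of
an equivariant $\OOO_Z$-module splits according to the characters of $I_{Z_1}$, and these
characters extend to~$A$. By Hilbert's Theorem~90, the module is generically a direct sum of
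sheaves $\psi\otimes\OOO_Z$ with $\psi\in\Lambda$. By Noetherian induction, the Grothendieck
group of equivariant torsion sheaves is generated by the classes
$\psi\otimes Rf_*\OOO_{\widetilde Z}$, where $f\colon\widetilde Z\to Z$ is an equivariant
resolution. Both sides of the congruence are additive, so it is enough to check it on these
classes.

If $Z$ is a prime divisor, then $\psi\,\varepsilon(Z)\equiv\varepsilon(Z)$ modulo $\mm^2$.
If $Z$ is irreducible of codimension at least~$2$, then
$\chi_A(\OOO_{\widetilde Z})\in J$ by Lemma~\ref{lem-deep} and
Proposition~\ref{prop-congruence}. If $Z$ is reducible, then the cohomology of
$\OOO_{\widetilde Z}$ is induced from a subgroup of index $p$. So
$\chi_A(\OOO_{\widetilde Z})$ is divisible by $1+\theta+\dots+\theta^{p-1}=(\theta-1)^{p-1}$
for a character $\theta$ of order $p$. This element lies in $\mm^2$ for odd $p$, and it lies
in $J$ for $p=2$ because $Q>2$.

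Finally, by Hilbert's Theorem~90 a sheaf of rank one is equivariantly isomorphic to $\OOO_X$
at the generic point. So the classes of these two sheaves differ by classes of torsion
sheaves.
\end{proof}

\section{Actions of groups of Fermat type}
\label{sec-unique}

The goal of this section is the following result. All maps in it are equivariant up to an
automorphism of~$A$.

\begin{theorem}
\label{thm-unique}
Let $A$ be a $2$-group of Fermat type, or let $A=\CG_p^p$. Let $X$ be a rationally connected
variety of dimension $n=c(A)$ with a faithful action of $A$. Then $X$ is birational
to~$F_A$. If $X$ is of $A$-Fano type, then $X\cong F_A$.
\end{theorem}

For $n=1$ this is the uniqueness of the Klein four-group in $\mathrm{PGL}_2(\KK)$ up to
conjugation. So we assume that $n\geqslant2$. In Subsections~\ref{subsec-sections}
and~\ref{subsec-quotient} the variety $X$ is an $A\QQ$-Fano variety. We put $Y=X/A$ and
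denote the branch divisor by $\Delta$. The variety $Y$ is $\QQ$-factorial of Picard rank one,
and $(Y,\Delta)$ is klt.

\subsection{Invariant anti-canonical divisors}
\label{subsec-sections}

\begin{proposition}
\label{prop-sections}
One has $h^0(X,-K_X)\geqslant p+1$. Every invariant member of $|-K_X|$ is a prime divisor
whose inertia group has order~$Q$.
\end{proposition}

\begin{proof}
We have $\chi_A(\OOO_X)=1$. So Proposition~\ref{prop-torsion} gives
\begin{equation}
\label{eq-unit}
\chi(X,\mathscr L)\equiv1\pmod p
\end{equation}
for every equivariant coherent sheaf $\mathscr L$ of rank one. By the Kawamata--Viehweg
theorem, $h^0(X,-K_X)\equiv1\pmod p$. Serre duality gives $\chi_A(\OOO_X(K_X))=(-1)^n$, and
this equals $1$ in $\FF_p$ by~\eqref{eq-unit}.

Call an invariant prime divisor $P$ \emph{special} if $\varepsilon(P)\notin J$. In this case
$|I_P|=Q$. Special divisors exist. Indeed, otherwise $\chi_A(\OOO_X(D))\equiv1\pmod J$ for all
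invariant divisors~$D$. But if $D$ is the divisor of a semi-invariant function whose character
$\psi$ has order $Q$, then $\chi_A(\OOO_X(-D))=\psi$, which contradicts~\eqref{eq-J}.

Let $s\in H^0(X,-K_X)$ be an eigenvector with character $\psi$, and let $S$ be its divisor.
Multiplication by $s$ gives equivariant inclusions
\[
\psi\otimes\OOO_X(K_X)\subset\OOO_X,\qquad\psi\otimes\OOO_X\subset\OOO_X(-K_X).
\]
Applying Proposition~\ref{prop-torsion} to the two quotients, we get
\begin{equation}
\label{eq-two}
1-\psi\equiv\sum_P\mult_P(S)\,\varepsilon(P)\equiv\chi_A(\OOO_X(-K_X))-\psi\pmod J.
\end{equation}

We claim that $S$ contains a special divisor. If $\ord\psi=Q$, this follows from
\eqref{eq-J} and~\eqref{eq-two}. If $\ord\psi<Q$, take any special divisor $P$. A generator of
$I_P$ acts on the fiber of $\OOO_X(-K_X)$ at a general point of $P$ by a primitive $Q$-th root
of unity, so $s$ vanishes along~$P$.

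Write $S=P+P'$ with $P$ special. If $P'\neq0$, then $-K_X-P\sim P'$ is ample, and all the
cohomology of $\OOO_X(-P)$ vanishes. This contradicts~\eqref{eq-unit}. Hence $S=P$, and
$1-\psi\notin J$ by~\eqref{eq-two}. On the other hand, \eqref{eq-two} shows that
$\chi_A(\OOO_X(-K_X))\equiv1\pmod J$. So $s$ does not span $H^0(X,-K_X)$, and therefore
$h^0(X,-K_X)\geqslant p+1$.
\end{proof}

Choose linearly independent eigenvectors $s_0,\dots,s_p\in H^0(X,-K_X)$. Let $S_i$ be their
divisors, and let $D_i\subset Y$ be the images of the $S_i$. The $D_i$ are distinct components
of $\Delta$ with coefficient $1-1/Q$. The functions $(s_i/s_j)^Q$ are invariant, so
\begin{equation}
\label{eq-Di}
D_0\sim D_1\sim\dots\sim D_p,\qquad-(K_Y+\Delta)\sim_{\QQ}\frac1QD_0.
\end{equation}

\subsection{The quotient}
\label{subsec-quotient}

\begin{lemma}
\label{lem-elementary}
If $A=\CG_p^p$, then $X\cong F_A$.
\end{lemma}

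\begin{proof}
Here $Q=p=n+1$. The coefficients of $D_0,\dots,D_p$ in $\Delta$ add up to $p-1/p>n$. By~(F4)
these divisors have no common point, so $D_0$ is Cartier and $|D_0|$ is base point free.
By~\eqref{eq-Di} we have $-K_Y\equiv rD_0$ with $r\geqslant n+1$, and equality holds only if
$\Delta$ has no other components. By vanishing, the polynomial $\chi(Y,\OOO_Y(tD_0))$ has roots
$-1,\dots,-n$ and takes the value $1$ at $t=0$. Hence $D_0^n=1$ and $h^0(Y,D_0)=n+1$. So
$|D_0|$ gives an isomorphism $Y\cong\PP^n$, and $r=n+1$. Now apply
Lemma~\ref{lem-recognize}.
\end{proof}

In the rest of this subsection $p=2$, so that $Q\geqslant4$. Let $g_i$ generate $I_{S_i}$. For
distinct $i,j,k$, the element $g_i$ multiplies $s_i/s_j$ by a primitive $Q$-th root of unity
and fixes $s_j/s_k$. The characters of $s_0/s_2$ and $s_1/s_2$ show that
$\langle g_0,g_1\rangle\cong\CG_Q^2$ is a direct factor of $A$.

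Put $\tau=g_1^{Q/2}$ and $X'=X/\langle\tau\rangle$, and let $S'\subset X'$ be the image of
$S_0$. The group
\[
A'=A/\langle g_0,\tau\rangle
\]
acts faithfully on $S'$. It is obtained from $A$ by replacing $\CG_Q^2$ with $\CG_{Q/2}$. So it
is of Fermat type, $c(A')=n-1$, and its exponent $Q'$ equals $Q$ or $Q/2$.

The involution $\tau$ changes the signs of $s_1/s_0$ and $s_1/s_2$. Hence $S_1$ is the only
prime divisor that it fixes pointwise. It follows that $K_{X'}+S'$ is the pullback of $K_Y+B$,
where
\[
B=\Delta+\frac1QD_0-\frac1QD_1.
\]
By~\eqref{eq-Di}, the divisor $-(K_Y+B)$ is ample.

\begin{lemma}
\label{lem-plt}
The pair $(Y,\Delta+\frac1QD_0)$ is lc. The pairs $(X',S')$ and $(Y,B)$ are plt.
\end{lemma}

\begin{proof}
Let $\mathscr J$ be the multiplier ideal of $(X,\lambda S_0)$ for $0<\lambda<1$. By Nadel's
theorem its higher cohomology vanishes. So $h^0(\mathscr J)\neq0$ by~\eqref{eq-unit}, that is,
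$\mathscr J=\OOO_X$. Thus $(X,S_0)$ is lc. This proves the first assertion and shows that
$(X',S')$ is lc.

Suppose that $(X',S')$ is not plt. By~(F2), its minimal lc center $Z'$ is an invariant
rationally connected subvariety of codimension at least $2$. The preimage $Z\subset X$ of $Z'$
has at most two components, and $\tau$ permutes them transitively. Since $\tau$ is a square in
$A$, the variety $Z$ is irreducible. The group $A/\langle I_Z,\tau\rangle$ acts faithfully on
$Z'$. If $\tau\notin I_Z$, then the image of $g_1$ in $A/I_Z$ has order $Q$ and so generates a
direct factor. In this case passing to the quotient by $\tau$ lowers the complexity by exactly
$1/Q$. So in any case Corollary~\ref{cor-bound} gives
\[
\dim Z\geqslant c(A/\langle I_Z,\tau\rangle)\geqslant c(A/I_Z)-\frac1Q.
\]
This contradicts Lemma~\ref{lem-deep}. Hence $(X',S')$ is plt, and so is $(Y,B)$.
\end{proof}

\begin{lemma}
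\label{lem-step}
Assume that $p=2$ and that Theorem~\ref{thm-unique} holds for $A'$. Then $X\cong F_A$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem-plt} and adjunction, $S'$ and $D_0$ are normal, and $S'$ is of $A'$-Fano
type. Hence $S'\cong F_{A'}$ and $D_0\cong\PP^{n-1}$. The branch divisor $\Delta'$ of
$S'\to D_0$ is supported on $n+1$ hyperplanes, and $\deg(K_{D_0}+\Delta')=-1/Q'$.

Let $P\subset D_0$ be a prime divisor. Since $1+2(1-1/Q)>2$, Lemma~\ref{lem-plt} and~(F4) show
that $P\not\subset D_1\cap D_2$. By~\eqref{eq-Di}, the divisor $D_0$ is Cartier at the generic
point of $P$, and so $Y$ is smooth there. In particular, $D_1|_{D_0}$ and $D_2|_{D_0}$ are
integral divisors of the same degree $\delta\geqslant1$ without common components. Put
\[
\Theta=\Bigl(\Delta-\bigl(1-\tfrac1Q\bigr)D_0\Bigr)\Big|_{D_0},\qquad
\Theta_1=(B-D_0)|_{D_0}=\Theta-\frac1QD_1|_{D_0}.
\]
By adjunction, $K_{D_0}+\Theta\sim_{\QQ}0$ and $(D_0,\Theta_1)$ is klt. All coefficients of $B$
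are at least $1/2$. Hence $P$ lies on at most one component of $\Delta$ other than $D_0$, and
such a component is transversal to $D_0$ at the generic point of $P$.

The pullback of $K_{D_0}+\Theta_1$ to $S'$ equals $(K_{X'}+S')|_{S'}$, which is the sum of
$K_{S'}$ and an effective divisor. So $\Theta_1\geqslant\Delta'$, and we have
\[
\Theta-\Delta'\geqslant\frac1QD_1|_{D_0},\qquad\deg(\Theta-\Delta')=\frac1{Q'}.
\]
If $Q'=Q/2$, then all coefficients of $\Delta'$ are at most $1-2/Q$, and the inequality
improves to $\Theta-\Delta'\geqslant\frac1Q(D_1+D_2)|_{D_0}$. Comparing degrees, we find in both
cases that $\delta=1$ and that the coefficients of $\Theta-\Delta'$ are at most $1/Q$. Thus
$\Theta$ and $\Delta'$ have the same support, which consists of $n+1$ hyperplanes.

Next we show that $Y\cong\PP^n$. By~(F5), the quotient $\OOO_Y(D_0)/\OOO_Y$ is a
Cohen--Macaulay sheaf of rank one on $D_0$. Since $\delta=1$, it is isomorphic to
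$\OOO_{\PP^{n-1}}(1)$. As $H^1(Y,\OOO_Y)=0$, we get $h^0(Y,D_0)=n+1$. Moreover, every
hyperplane in $D_0$ is cut out, in codimension one, by some $D\in|D_0|$. The divisor $D$ is
$\QQ$-Cartier, so $D\cap D_0$ has pure codimension one in $D_0$ and coincides with this
hyperplane. Therefore $|D_0|$ has no base points, $D_0$ is Cartier, and $D_0^n=1$. It follows
that $|D_0|$ gives an isomorphism $Y\cong\PP^n$.

The complement $Y\setminus D_0$ is an affine space. So $A$ is generated by the inertia groups
over the components of $\Delta$ other than $D_0$, and there are at least $n+1$ such components.
By the description of $\Theta$, their degrees add up to $n+1$. Hence $\Delta$ is supported on
$n+2$ hyperplanes, and we conclude by Lemma~\ref{lem-recognize}.
\end{proof}

\subsection{The general case}

\begin{proof}[Proof of Theorem~\ref{thm-unique}]
We use induction on $n$. Consider an $A\QQ$-Mori fiber space $W\to T$ birational to $X$. Let
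$N$ be the kernel of the action on $T$. It acts faithfully on a general fiber. By
Corollary~\ref{cor-bound},
\[
n=c(A)\leqslant c(N)+c(A/N)\leqslant(n-\dim T)+\dim T.
\]
So $c(A/N)=\dim T$, and $A\cong N\times A/N$ by Lemma~\ref{lem-subadditive}. By
Remark~\ref{rem-indecomposable}, the base $T$ is a point. Then $W\cong F_A$ by
Lemma~\ref{lem-elementary} or Lemma~\ref{lem-step}. This proves the first assertion.

Now let $X$ be of $A$-Fano type, with boundary $B_X$. Let $\widetilde X\to X$ be an equivariant
$A\QQ$-factorial terminalization of $(X,B_X)$. Then $-K_{\widetilde X}$ is big. By the above,
the equivariant MMP gives a birational contraction $\widetilde X\dashrightarrow F_A$. Suppose
that it contracts a prime divisor~$E$. Choose an effective invariant $\QQ$-divisor
$\widetilde D\sim_{\QQ}-K_{\widetilde X}$ whose support contains $E$, and let $D$ be its image
on $F_A$. Since $K_{\widetilde X}+\widetilde D\sim_{\QQ}0$, we get
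$a(E,F_A,D)=a(E,\widetilde X,\widetilde D)<1$. This contradicts Lemma~\ref{lem-canonical}.

So the map is an isomorphism in codimension one. Hence $\widetilde X$ has invariant Picard
rank one. It follows that $\widetilde X=X$ is a Fano variety, and that $X\cong F_A$.
\end{proof}

\section{Abelian groups}
\label{sec-abelian}

\subsection{Rigidity}
Let $A$ be a $2$-group of Fermat type with $q_1=2$. We use the notation of
Subsection~\ref{subsec-fermat}, so that $w_1=Q/2$ and $w_2$ is the next largest weight. For a
power $r$ of $2$ put
\[
\beta(r)=\sum_{w_i<r}w_i.
\]
Recall that $\beta(2)\geqslant3$. We need three standard results.

\begin{itemize}
\item[(R1)] Let $X$ be a terminal Fano variety with $\operatorname{Cl}(X)=\ZZ K_X$. If
$(X,\frac1m\MM)$ is canonical for every mobile linear system $\MM\subset|-mK_X|$, then $X$ is
birationally super-rigid, and in particular not rational. This is the Noether--Fano
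inequality, see~\cite{Co00}.
\item[(R2)] Let $\MM$ be a mobile linear system on a smooth surface germ $x\in S$. If
$(S,\lambda\MM)$ is not lc, then two general members of $\MM$ have local intersection number
greater than $4/\lambda^2$, see~\cite[Theorem~3.1]{Co00}.
\item[(R3)] On a smooth hypersurface of dimension at least $3$ in a projective space, a member
of $|\OOO(m)|$ has multiplicity at most $m$ along every curve,
see~\cite[Proposition~5]{Pu02}.
\end{itemize}

\begin{proposition}
\label{prop-rigid}
Assume that $n\geqslant5$, or that $n=4$ and $w_2=1$. Assume also that $\beta(r)>4r$ for every
power $r$ of $2$ with $4\leqslant r\leqslant w_2$. Then $F_A$ is birationally super-rigid and
not rational.
\end{proposition}

\begin{proof}
Put $X=F_A$, and let $C$ be the affine cone over $X$ with its vertex removed. The variety $C$
is smooth, and $\mathbb G_m$ acts on it freely in codimension one. An isolated hypersurface
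singularity of dimension at least $4$ is factorial by Grothendieck's theorem. So
$\operatorname{Cl}(X)$ is generated by $\OOO_X(1)=\OOO_X(-K_X)$.

\emph{Step 1: local charts.}
Let $E$ be an exceptional divisor over $X$. Choose a coordinate $x_i$ that does not vanish
identically on its center, and put $U=C\cap\{x_i=1\}$. At each point of $U$ some other
coordinate is non-zero, and the remaining $n$ coordinates give local parameters. The map
$\mathbb G_m\times U\to C$ is \'etale. The map $U\to X$ is a quotient by $\mu_{w_i}$ onto an
open subset, and it is \'etale in codimension one.

Let $E_U$ be a divisor over $U$ lying over $E$, let $r$ be its ramification index, and let
$Z\subset U$ be its center. Put $k=\operatorname{codim}Z$ and $a=a(E_U,U,0)=r\cdot a(E,X,0)$.
The group $\mu_r$ fixes $Z$ pointwise, so $r\leqslant w_2$. It acts trivially on $E_U$ and
faithfully on the normal line at a general point of $E_U$. Hence, for $w_j<r$, the number
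$\ord_{E_U}(x_j)$ is an odd multiple of $w_j$. In particular, all these $x_j$ vanish on $Z$. We
obtain
\begin{equation}
\label{eq-a}
a\geqslant\beta(r),\qquad a\geqslant k\geqslant2,\qquad k\geqslant3\ \text{ if }\ r\geqslant2.
\end{equation}
Thus $a>r$ in all cases, and $X$ is terminal.

\emph{Step 2: bounds for mobile linear systems.}
Let $\MM\subset|\OOO_X(m)|$ be mobile. We denote its pullbacks by the same letter. We claim
that on $U$ the following holds:
\begin{enumerate}
\item the pair $(U,\frac{\sqrt2}m\MM)$ is lc;
\item $\mult_x\MM\leqslant\sqrt2\,m$ for every point $x$;
\item $\mult_Z\MM\leqslant m$ if $\dim Z>0$.
\end{enumerate}

The substitution $x_j=\xi_j^{w_j}$ for $j\neq1$ gives a finite map to $X$ from the smooth
double cover
\[
V=\Bigl\{x_1^2+\sum_{j\neq1}\xi_j^Q=0\Bigr\}
\]
of $\PP^n$. The sheaf $\OOO_V(1)$ is ample and globally generated, and the intersection of two
general members of $\MM$ on $V$ has degree $2m^2$. So this intersection has multiplicity at most
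$2m^2$ at every point. This gives (2) on $V$. Applying (R2) to general surface germs and using
inversion of adjunction, we get (1) on $V$. The substitution $x_j=\xi_j^{w_j}$ for all $j$
gives a finite map to $X$ from the Fermat hypersurface of degree $Q$ in $\PP^{n+1}$. On this
hypersurface (3) holds by~(R3).

Both maps lift to finite surjective maps from smooth punctured cones to $C$. Under pullback by
such a map multiplicities do not decrease, and a pair which is not lc remains not lc. So the
corresponding bounds hold on $C$, and hence on $U$.

\emph{Step 3: conclusion.}
Put $\nu=\frac1m\ord_{E_U}\MM$. By~(R1), it is enough to prove that $a-\nu\geqslant r$. Suppose
that $a-\nu<r$. By~(1) we have $a\geqslant\sqrt2\,\nu$, and so
\begin{equation}
\label{eq-upper}
a<(2+\sqrt2)\,r.
\end{equation}
By \eqref{eq-a} and the assumption on $\beta$, this forces $r\leqslant2$. In particular,
$k\geqslant r+1$.

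Assume that $\mult_Z\MM\leqslant\theta m$ for some $\theta>0$. Let $L_1,\dots,L_{k-1}$ be
general divisors containing $Z$ and smooth at its generic point. By inversion of adjunction,
the pair $(U,\frac1{\theta m}\MM+\sum L_i)$ is lc at this point. Hence
\[
a\geqslant\frac\nu\theta+k-1.
\]
If $\dim Z>0$, we may take $\theta=1$ by~(3). This gives $a-\nu\geqslant r$, a contradiction.

So $Z$ is a point, and $a\geqslant n\geqslant4$. By~\eqref{eq-upper} we have $r=2$ and
$a\leqslant6$. Then $w_2\geqslant2$, so $n\geqslant5$. Taking $\theta=\sqrt2$, we get
\[
a-\nu\geqslant a-\sqrt2\,(a-4)\geqslant6-2\sqrt2>2,
\]
which is again a contradiction.
\end{proof}

\subsection{Groups that do not embed into $\Cr_n$}

\begin{theorem}
\label{thm-abelian}
For every $n\geqslant3$, the group $A_n$ of Theorem~\ref{int-abelian} acts faithfully on a
rationally connected $n$-fold and does not embed into $\Cr_n$. There is a constant $\gamma>1$
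such that, for all large $n$, at least $\gamma^n$ pairwise non-isomorphic abelian $2$-groups
have these properties.
\end{theorem}

\begin{proof}
Let $A$ be a $2$-group of Fermat type with $c(A)=n$. It acts faithfully on $F_A$. By
Theorem~\ref{thm-unique}, it embeds into $\Cr_n$ only if $F_A$ is rational.

The group $A_n$ has $n+1$ cyclic factors, and
\[
\frac12+\frac{q-n}q+\frac{2n-q}{2q}=1.
\]
So it is of Fermat type. We have $w_2\leqslant2$, and $w_2=1$ for $n=4$. Hence
Proposition~\ref{prop-rigid} applies for all $n\geqslant4$. The case
$A_3=\CG_2\times\CG_4\times\CG_8^2$ is treated in~\cite{Lo26b}.

For the second assertion, write $n-8=e_1+\dots+e_s$ with $s\geqslant1$ and all
$e_i\in\{4,5\}$. Put $e_{s+1}=4$ and $Q=2^{s+4}$. Take one weight equal to $Q/2$, take
$2e_1+1$ weights equal to $1$, and for $1\leqslant i\leqslant s$ take $2e_{i+1}-e_i$ weights
equal to $2^i$. There are $n+2$ weights in total, $w_2=2^s$, and
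\[
\beta(2^i)=2^ie_i+1\qquad\text{for }1\leqslant i\leqslant s+1.
\]
In particular, the sum of all the weights is $Q+1$. So they come from a group of Fermat type,
and Proposition~\ref{prop-rigid} applies to this group. The group determines the sequence
$(e_i)$, and the number of such sequences grows exponentially with~$n$.
\end{proof}

\section{Stable rationality and infinite series}
\label{sec-series}

\subsection{Fermat hypersurfaces of prime degree}
We use the following form of the method of Koll\'ar~\cite{Ko95} and Totaro~\cite{To16}.

\begin{theorem}[{\cite[\S3]{CTP16b}, see also \cite[Proposition~4.1]{Ok16}}]
\label{thm-ctp}
Let $R$ be a discrete valuation ring with algebraically closed residue field of
characteristic $p>2$. Let $\mathscr X$ be a flat projective $R$-scheme with smooth generic
fiber. Assume that the special fiber is the cover $y^p=f$ of $\PP^d$, where $d\geqslant3$ and
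$f$ is a form of degree $mp\geqslant d+1$ all of whose critical points are non-degenerate. Then
the geometric generic fiber of $\mathscr X$ is not stably rational.
\end{theorem}

More precisely, the cited results show that the special fiber has a universally
$\mathrm{CH}_0$-trivial resolution which carries a non-zero regular $(d-1)$-form. The conclusion
then follows from \cite[Lemma~2.2]{To16} and \cite[Th\'eor\`eme~1.14]{CTP16a}.

\begin{proposition}
\label{prop-stable}
For a prime $p\geqslant5$, the Fermat hypersurface $F_p=\{\sum x_i^p=0\}\subset\PP^p$ is not
stably rational.
\end{proposition}

\begin{proof}
The assertion does not depend on the algebraically closed ground field of characteristic zero.
Let $R=W(\overline{\FF}_p)[\varpi]$, where $\varpi^p=p$. Put
\[
f=\frac1p\left(\Bigl(\sum x_i\Bigr)^p-\sum x_i^p\right)\in\ZZ[x_0,\dots,x_p],\qquad
\mathscr X=\Bigl\{\sum x_i=\varpi y,\ \ y^p=f\Bigr\}\subset\PP^{p+1}_R.
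\]
The scheme $\mathscr X$ is flat over $R$, and its generic fiber is $F_p$. Its special fiber is
the cover $y^p=f$ of the hyperplane $\Pi=\{\sum x_i=0\}\cong\PP^{p-1}$.

On $\Pi$ we have $\partial f/\partial x_i=-x_i^{p-1}$. So at a critical point $x$ of $f|_\Pi$
all the $x_i^{p-1}$ are equal, and we may assume that they are equal to $1$. The Hessian of $f$
at $x$ is the non-degenerate bilinear form $\sum u_iv_i/x_i$. With respect to this form,
$x^\perp=\{\sum u_i=0\}$. Hence the Hessian is non-degenerate on
$x^\perp/\langle x\rangle\cong T_x\Pi$, and Theorem~\ref{thm-ctp} applies.
\end{proof}

\begin{corollary}
\label{cor-rank}
For a prime $p\geqslant5$, the group $\CG_p^p$ does not act faithfully on a stably rational
variety of dimension $p-1$. The maximal rank of an abelian $p$-subgroup of $\Cr_{p-1}$ equals
$p-1$.
\end{corollary}

\begin{proof}
Combine Theorem~\ref{thm-unique} with Proposition~\ref{prop-stable}. The rank $p-1$ is attained
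in a torus.
\end{proof}

\subsection{Infinite series}
Recall that $\operatorname{Bir}(F_5)=\Aut(F_5)=\CG_5^5\rtimes\SG_6$, where the first equality is
due to Pukhlikov~\cite{Pu87}. The group $\Gamma=\CG_5^5\rtimes\AG_6$ is the unique subgroup of
index $2$ in $\Aut(F_5)$, and its centralizer is trivial. The $\AG_6$-module $\CG_5^5$ is
faithful and irreducible. So the only normal subgroups of $\Gamma$ are $1$, $\CG_5^5$,
and~$\Gamma$, and every quotient of $\Gamma$ has trivial center.

In the next proof, boundedness of Fano varieties is used to put a large $\ell$-group into a
torus. This is a known device, cf.~\cite{Xu18}.

\begin{theorem}
\label{thm-series}
For every $n\geqslant4$ there is a number $\ell_0$ with the following property. Let
$\ell>\ell_0$ be a prime, and let $G=\Gamma\times\CG_\ell^{\,n-4}$. Then $G$ acts faithfully on
$F_5\times\PP^{n-4}$. Every rationally connected $n$-fold $X$ with a faithful action of $G$ is
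birational to $F_5\times\PP^{n-4}$, and is not stably rational.
\end{theorem}

\begin{proof}
The product action on $F_5\times\PP^{n-4}$ is faithful. By~\cite{Bi21}, terminal Fano varieties
$W$ of dimension at most $n$ are bounded. So there are integers $m$, $N$, and $e$, depending only
on~$n$, such that $-mK_W$ is very ample, $h^0(W,-mK_W)\leqslant N$, and the image of $W$ is cut
out by forms of degree~$e$. Put $\ell_0=\max(5,e^N)$.

Run the $G$-equivariant MMP on a resolution of $X$, then on a resolution of the base of the
resulting Mori fiber space, and so on. We obtain a chain of $G$-invariant fields
\[
\KK=k_0\subset k_1\subset\dots\subset k_t=\KK(X).
\]
Here $k_j$ is the function field of a terminal Fano variety $W_j$ over $k_{j-1}$, and $G$ acts
on $W_j$ compatibly with its action on $k_{j-1}$. Let $G_j$ be the kernel of the action of $G$
on $k_j$. Since $\ell$ is coprime to $|\Gamma|$, we have $G_j=\Gamma_j\times L_j$, where
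$\Gamma_j$ is normal in $\Gamma$ and $L_j\subset\CG_\ell^{\,n-4}$. Let $\rho_j$ be the rank of
$L_{j-1}/L_j$, so that $\sum\rho_j=n-4$.

Fix $j$, and put $k=k_{j-1}$ and $V=H^0(W_j,-mK_{W_j})$. The $k$-vector space $V$ is a direct
sum of eigenspaces of $L_{j-1}$, and $G$ preserves each of them. Consider the split torus of
operators that are scalar on each eigenspace. Let $D$ be the stabilizer of $W_j$ in this torus.
It is defined by equations of degree $e$ in at most $N$ variables, so it has at most $e^N$
components by B\'ezout's theorem. Hence the image of $L_{j-1}$ lies in the identity component
$D^0$. The quotient $T_j$ of $D^0$ by scalars is a split torus which acts faithfully on $W_j$
and contains $L_{j-1}/L_j$. In particular, $\dim T_j\geqslant\rho_j$. The torus $T_j$ commutes
with $G_{j-1}$. Its elements of finite order are represented by operators with eigenvalues in
$\KK$, so they commute with the whole group~$G$.

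The action of $T_j$ is generically free. By Hilbert's Theorem~90, the variety $W_j$ is
birational over $k$ to $Z_j\times T_j$, where $k(Z_j)$ is the field of $T_j$-invariants. The
variety $Z_j$ is geometrically rationally connected, and
\begin{equation}
\label{eq-sum}
\sum_j\dim Z_j\leqslant n-\sum_j\rho_j=4.
\end{equation}
An element of $\Gamma_{j-1}/\Gamma_j$ that acts trivially on $k(Z_j)$ acts on the generic
$T_j$-orbit as a translation of finite order. So it is a torsion element of $T_j$, and hence it
is central in $\Gamma/\Gamma_j$. Thus it is trivial. We conclude that $\Gamma_{j-1}/\Gamma_j$
acts faithfully on $Z_j$ by birational maps.

Now let $j$ be the index with $\Gamma_{j-1}\neq1$ and $\Gamma_j=1$. Then $\Gamma_{j-1}$
contains $\CG_5^5$, so $\dim Z_j\geqslant4$ by Corollary~\ref{cor-bound}. By~\eqref{eq-sum} we
get $\dim Z_j=4$, and $Z_i$ is a point for $i\neq j$. For these $i$ the extension $k_i/k_{i-1}$
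is purely transcendental, and $\Gamma_i=\Gamma_{i-1}$. Therefore $\Gamma_{j-1}=\Gamma$.

By Theorem~\ref{thm-unique}, there is a birational map $\phi\colon Z_j\dashrightarrow F_5$ over
the algebraic closure of $k=k_{j-1}$. It conjugates $\Gamma$ onto the subgroup of index $2$ in
$\Aut(F_5)$, all of whose elements are defined over $\KK$. So for every Galois conjugate $\phi'$
of $\phi$, the map $\phi'\circ\phi^{-1}$ centralizes this subgroup, and hence is the identity.
Thus $\phi$ is defined over $k$. It follows that $\KK(X)$ is purely transcendental over
$\KK(F_5)$. The last assertion follows from Proposition~\ref{prop-stable}.
\end{proof}

\section{Examples and questions}
\label{sec-questions}

\begin{example}
The first new cases of Theorem~\ref{thm-abelian} are listed below. The last column gives the
only rationally connected $n$-fold, up to birational equivalence, on which $A_n$ acts
faithfully.
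\[
\begin{array}{|c|c|c|}
\hline
n&A_n&F_{A_n}\\
\hline
4&\CG_2\times\CG_8^4&X_8\subset\PP(1^5,4)\\
5&\CG_2\times\CG_8^3\times\CG_{16}^2&X_{16}\subset\PP(1^3,2^3,8)\\
6&\CG_2\times\CG_8^2\times\CG_{16}^4&X_{16}\subset\PP(1^5,2^2,8)\\
7&\CG_2\times\CG_8\times\CG_{16}^6&X_{16}\subset\PP(1^7,2,8)\\
8&\CG_2\times\CG_{16}^8&X_{16}\subset\PP(1^9,8)\\
\hline
\end{array}
\]
\end{example}

In~\cite{LPT25} it is shown that $\PP^2$ is $G$-birationally super-rigid exactly when its
$G$-coregularity is maximal. The varieties studied here behave differently.

\begin{example}
Let $A$ be of Fermat type with $c(A)=n\geqslant2$, and let $D\sim_{\QQ}-K_{F_A}$ be effective
and invariant. Since $D$ is the pullback of a divisor of degree $1/Q$ on $\PP^n$, its
coefficients are at most~$1$. The value $1$ occurs only for $D=\{x_i=0\}$ with $w_i=1$. By
Lemma~\ref{lem-canonical}, the pair $(F_A,D)$ is lc, and its dual complex is empty or a point.
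So, in the notation of~\cite{LPT25}, we have $\mathrm{lct}_A(F_A)=1$ and
$\mathrm{coreg}_A(F_A)=n-1$. At the same time, the same lemma and the Noether--Fano inequality
show that the varieties of Proposition~\ref{prop-rigid} are $A$-birationally super-rigid.
\end{example}

The abelian groups of Theorem~\ref{thm-abelian} have rank $n+1$, and the groups of
Theorem~\ref{thm-series} act faithfully on $\PP^5\times\PP^{n-4}$. So for each of them the least
rank of a Cremona group containing it is exactly $n+1$.

\begin{question}
Is there a finite group which acts faithfully on a rationally connected $n$-fold but does not
embed into $\Cr_{n+1}$? Can the gap be arbitrarily large?
\end{question}

Corollary~\ref{cor-rank} suggests the following.

\begin{question}
Let $p\geqslant5$ be a prime. Is there any $n$ for which $\CG_p^{\,n+1}$ embeds into $\Cr_n$?
\end{question}

\end{document}
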